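\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Fk}{\mathcal{F}}
\newcommand{\Dk}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\gap}{\mathrm{gap}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title[Absolute continuity for all ratios close to one]{Absolute continuity of self-similar measures for all contraction ratios close to one}
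\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a self-similar measure in the complex plane whose rotation angles form a Diophantine vector with at least four coordinates is either an atom or absolutely continuous, for all contraction ratios close enough to $1$ and all translations. There is no exceptional set and no separation assumption. We obtain a similar result on the line. In dimension three and higher we obtain one for arbitrary dense rotations, without a spectral gap, provided two cylinder maps differ by a translation.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

The \emph{Bernoulli convolution} with parameter $\lam\in(1/2,1)$ is the law of $\sum_n\pm\lam^n$, where the signs are independent and fair. Erd\H{o}s showed that it is singular when $1/\lam$ is a Pisot number \cite{Erdos39}, and absolutely continuous for almost all $\lam$ near $1$ \cite{Erdos40}. The set of singular parameters is now known to have zero Hausdorff dimension \cite{Shmerkin14}, and it has recently been shown to contain some non-Pisot parameters as well \cite{OpenAI}. A basic open question is whether absolute continuity holds for \emph{all} $\lam$ near $1$. Even the weaker statement that the dimension equals $1$ for all such $\lam$ is known only under Lehmer's conjecture \cite{BV20,Varju19dim}.

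The situation is similar for other self-similar measures on the line and in the plane. Shmerkin and Solomyak \cite{SS16} proved that complex Bernoulli convolutions, and homogeneous planar self-similar measures in general, are absolutely continuous in the supercritical region outside a zero-dimensional set of non-real contractions. See \cite{CS24} for the integrability of the densities, and \cite{SSS18,SolSp23} for almost sure results in the non-homogeneous case. These proofs rely on the Erd\H{o}s--Kahane argument for power Fourier decay, whose exceptional set is not known to avoid a neighborhood of $1$. The solution of the exact overlaps conjecture on the line \cite{KK26,OpenAIdim} concerns dimension, and does not remove these exceptions. A second line of work \cite{Varju19,KK24,KK26Lp} proves absolute continuity for individual parameters. It requires quantitative separation of cylinders, which is verified for algebraic parameters that are close to $1$ in terms of their height.

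To our knowledge, the only general result covering all ratios near $1$ is the following theorem of Lindenstrauss and Varj\'u. Given a finite set $\Lambda$, let $\PP_\Lambda$ denote the set of probability vectors $(p_i)_{i\in\Lambda}$ with positive entries. We consider iterated function systems (IFS)
\begin{equation}\label{eq:IFS}
f_i(x)=r_iU_ix+a_i\qquad(i\in\Lambda)
\end{equation}
on $\R^d$, with $0<r_i<1$ and $U_i$ orthogonal. For $p\in\PP_\Lambda$, the associated self-similar measure is the unique probability measure with $\nu=\sum_ip_i\,f_i\nu$.

\begin{thm}[{\cite[Theorem 1.3]{LV16}}]\label{thm:LV}
Let $d\ge3$ and $U_i\in\SO(d)$, and suppose that convolution with $\sum_ip_i\delta_{U_i}$ has norm less than $1$ on the functions of mean zero in $L^2(\SO(d))$. For every $n$ there is $\rho<1$ such that, whenever all $r_i>\rho$ and the $f_i$ have no common fixed point, $\nu$ has a $C^n$ density.
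\end{thm}

This spectral gap hypothesis is known for dense groups of rotations with algebraic entries \cite{BdS16}. It never holds in the plane, where rotations commute. The main point of this article is that absolute continuity needs much less: it is enough that the random walk of the linear parts be \emph{transient} in a quantitative sense.

Write $\|x\|_\Z$ for the distance from $x$ to the nearest integer. A vector $\theta\in\R^k$ is \emph{Diophantine} if there are $c,b>0$ such that
\begin{equation}\label{eq:dioph}
\|\langle n,\theta\rangle\|_\Z\ge c\,|n|_\infty^{-b}\quad\text{for all }n\in\Z^k\setminus\{0\}.
\end{equation}
Almost every vector is Diophantine. By Liouville's inequality, so is every vector of algebraic numbers that, together with $1$, are linearly independent over $\Q$. An example is $(2^{1/5},2^{2/5},2^{3/5},2^{4/5})$. Our first main result is the following.

\begin{mainthm}\label{mainthm:plane}
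Let $(\theta_i)_{i\in\Lambda}$ be real numbers whose distinct values form a Diophantine vector with at least four coordinates. For every $p\in\PP_\Lambda$ and $q\in(1,\infty)$ there is $\rho<1$ with the following property. For all $r\in(\rho,1)^\Lambda$ and all $a\in\C^\Lambda$, the self-similar measure of the IFS
\[
\bigl(z\mapsto r_ie^{2\pi\sqrt{-1}\,\theta_i}z+a_i\bigr)_{i\in\Lambda}
\]
is absolutely continuous with a density in $L^q$, unless the maps have a common fixed point.
\end{mainthm}

\begin{rems}
\begin{enumerate}
\item The ratios may be equal or different, algebraic or transcendental. The threshold $\rho$ does not depend on the translations, and exact overlaps are allowed. If there is a common fixed point, the measure is an atom.
\item The number four comes from the transience of random walks on $\Z^{k-1}$ for $k\ge4$. In particular, the theorem does not cover complex Bernoulli convolutions themselves, which have a single angle; see Section \ref{subsec:open}. It does cover their randomly rotated versions; see Section \ref{subsec:rotated}.
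\end{enumerate}
\end{rems}

On the line, the logarithms of the ratios take over the role of the angles.

\begin{mainthm}\label{mainthm:line}
Let $(\alpha_i)_{i\in\Lambda}$ be positive numbers whose distinct values form a Diophantine vector with at least four coordinates. For every $p\in\PP_\Lambda$ and $q\in(1,\infty)$ there is $\rho<1$ such that, for all $\lam\in(\rho,1)$ and all $a\in\R^\Lambda$, the self-similar measure of the IFS $(x\mapsto\lam^{\alpha_i}x+a_i)_{i\in\Lambda}$ is absolutely continuous with a density in $L^q$, unless the maps have a common fixed point.
\end{mainthm}

In higher dimensions no arithmetic assumption is needed. For a word $w=i_1\ldots i_n$ we write $f_w=f_{i_1}\circ\cdots\circ f_{i_n}$, $U_w=U_{i_1}\cdots U_{i_n}$ and $p_w=p_{i_1}\cdots p_{i_n}$.

\begin{mainthm}\label{mainthm:space}
Let $d\ge3$, and suppose that $(U_i^0)_{i\in\Lambda}$ generate a dense subgroup of $\SO(d)$. For every $p\in\PP_\Lambda$, $q\in(1,\infty)$ and $\ell_0\ge1$ there are $\rho<1$ and a neighborhood $\mathcal U$ of $(U_i^0)$ in $\SO(d)^\Lambda$ with the following property. Let $(f_i)$ be any IFS as in \eqref{eq:IFS} with $(U_i)\in\mathcal U$ and all $r_i>\rho$. If $f_{u'}-f_u$ is a non-zero constant for two words $u,u'$ of equal length at most $\ell_0$, then $\nu$ is absolutely continuous with a density in $L^q$.
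\end{mainthm}

\begin{rems}
\begin{enumerate}
\item The last hypothesis holds if two of the maps have the same linear part and different translations. It also holds, for large $\ell_0$, if $U_w=U_{w'}$ for two words such that $f_w$ and $f_{w'}$ do not commute: take $u=ww'$ and $u'=w'w$.
\item Compared with Theorem \ref{thm:LV}, we need this extra hypothesis and we get less regularity. In exchange, we assume no spectral gap, and the conclusion holds on an open set of rotations. For \emph{projections} of self-similar measures with dense rotations in dimension $d\ge3$, absolute continuity without arithmetic assumptions was recently proved by Jin and Sahlsten \cite{JS26}.
\end{enumerate}
\end{rems}

All three theorems follow from one criterion. Given an IFS \eqref{eq:IFS} and $p\in\PP_\Lambda$, let $\Gamma_n$ be the linear part of $f_{i_1\ldots i_n}$, where the letters are chosen independently with law $p$. Put
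\[
D=\Bigl(\max_i\log(1/r_i)\Bigr)^{-1},
\]
so that $D$ is large exactly when all the ratios are close to $1$.

\begin{mainthm}\label{mainthm:criterion}
Given $d,\ell\ge1$, $p\in\PP_\Lambda$, $q\in(1,\infty)$, $a>0$ and $\beta>1$, there is $D_0$ such that the following holds. Suppose that $D\ge D_0$, and that:
\begin{enumerate}
\item[\rm(S)] There are $u,u'\in\Lambda^\ell$ such that $f_{u'}-f_u$ is a constant $v\ne0$, and for every unit vector $e$ there is $w\in\Lambda^\ell$ with $|\langle e,U_wv\rangle|\ge|v|/\ell$.
\item[\rm(N)] For all $t\ge D$ and all non-zero $\xi,\zeta\in\R^d$,
\[
\PP\bigl(|\Gamma_n^{\top}\xi-\zeta|\le t^{-a}|\zeta|\text{ for some }n\in[t,t^2]\bigr)\le t^{-\beta}.
\]
\end{enumerate}
Then $\nu$ is absolutely continuous with a density in $L^q$.
\end{mainthm}

We describe the proof. Following \cite{GSSY16,SSS18}, we write $\nu$ as an average of random infinite convolutions $\nu_\om$. In those papers one shows that almost every $\nu_\om$ is absolutely continuous, and this is where parameters must be excluded. We make no such attempt, and allow each $\nu_\om$ to be singular. As in the arguments of Erd\H{o}s, Kahane and Kaufman \cite{Erdos40,Kahane71,Kaufman84}, the frequencies at which $\widehat{\nu_\om}$ is large form a sparse set. For \emph{independent} environments $\om,\om'$, hypothesis (N) says that these sets are aligned at a given scale only with summable probability. The joint density of independent copies can grow only at aligned scales, and we show that it stays bounded on average. This is modeled on the second moment proof of weak disorder for directed polymers \cite{IS88,Bolthausen89}, with Khas'minskii's argument \cite{Khas59} used to sum over the scales. Neither power Fourier decay nor any theorem on the dimension of self-similar measures is used.

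Some variants and the remaining open cases are discussed in Section \ref{sec:further}.

\section{Weak disorder: Proof of Theorem \ref{mainthm:criterion}}\label{sec:criterion}

We first set up the random convolutions. A \emph{round} is a triple $(L,z,V)$, where $L$ is a linear similarity of $\R^d$, $z\in\R^d$, and $V$ is a finite list of vectors. An \emph{environment} is a sequence $\om=(L_s,z_s,V_s)_{s\ge1}$ of i.i.d.\ rounds taking finitely many values. Put $A_0=\mathrm{Id}$ and $A_s=L_1\cdots L_s$. For fixed $\om$, let $\nu_\om$ be the law of
\begin{equation}\label{eq:model}
\sum_{s=1}^\infty A_{s-1}\Bigl(z_s+\sum_{y\in V_s}\eps_{s,y}\,y\Bigr),
\end{equation}
where the $\eps_{s,y}$ are independent and uniform in $\{0,1\}$.

\begin{prop}\label{prop:model}
Given $d\ge1$, an integer $q\ge2$, $c>0$, $\beta>1$ and $a\ge2\beta$, there is $D_0$ such that the following holds. Suppose that $D\ge D_0$, and that:
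\begin{enumerate}
\item[\rm(R1)] We have $1/3\le\|L_s\|\le1/2$, $\#V_s\le D$, and $|y|\le1$ for $y\in V_s$.
\item[\rm(R2)] With probability at least $1-e^{-cD}$ a round is \emph{good}, meaning that $\sum_{y\in V_s}\langle e,y\rangle^2\ge cD$ for every unit vector $e$.
\item[\rm(R3)] For all real $s\ge2$ and all non-zero $\xi,\zeta\in\R^d$,
\[
\PP\bigl(|A_n^\top\xi-\zeta|\le(sD)^{-a}|\zeta|\text{ for some }n\in[s,8s]\bigr)\le s^{-\beta}.
\]
\end{enumerate}
Then the measure $\EE\nu_\om$ is absolutely continuous with a density in $L^q$.
\end{prop}

We show first how this implies the criterion.

\begin{proof}[Proof of Theorem \ref{mainthm:criterion}]
Since $\nu$ has compact support, we may assume that $q\ge2$ is an integer. Increasing $a$ weakens (N), so we may assume that $a\ge2\beta$. After conjugating by a homothety, $|v|=1$. Throughout, $D$ is large in terms of the data in the statement.

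Cut the random sequence of letters into \emph{blocks} of length $\ell$, and put $p_*=\min(p_u,p_{u'})$. We generate each block from a \emph{symbol} in $\Lambda^\ell\cup\{*\}$ and an independent fair coin $\eps\in\{0,1\}$. The symbol $*$ has probability $2p_*$, and stands for the map $f_u+\eps v$, which is $f_u$ or $f_{u'}$. A symbol $w\in\Lambda^\ell$ stands for $f_w$. It has probability $p_w-p_*$ if $w\in\{u,u'\}$, and $p_w$ otherwise. This gives the correct law, and the linear part of a block depends only on its symbol.

Next, group consecutive blocks into rounds. A round ends as soon as the product of the ratios of its blocks is at most $1/2$. Each block has ratio at least $e^{-\ell/D}$, so this product is at least $1/3$. Put $n_0=\lfloor D/(10\ell)\rfloor$. The first $n_0$ blocks have total ratio at least $e^{-1/10}>0.9$, so every round has more than $n_0$ blocks. Call a coin \emph{free} if it belongs to a symbol $*$ among the first $n_0$ blocks of its round. The composition of the maps in a round has the form
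\[
x\mapsto Lx+z+\sum_{y\in V}\eps_y\,y,
\]
where the $\eps_y$ are the free coins. Here each $y$ is the image of $v$ under the linear part of the preceding blocks of the round, and $(L,z,V)$ is determined by the symbols and the remaining coins. These triples are i.i.d., take finitely many values, and satisfy (R1). Given all of them, the free coins are independent and fair. Hence $\nu=\EE\nu_\om$.

To check (R2), let $\sigma=(\min_ip_i)^\ell$, fix a unit vector $e$, and split the first $n_0$ blocks of a round into consecutive pairs. Condition on the blocks before a given pair, and let $O$ be the product of their orthogonal parts. Apply (S) to $O^\top e$ to get a word $w$. With probability at least $\sigma^2$, the first block of the pair has the same linear part as $f_w$ and the second has symbol $*$. In that case $V$ receives a vector $y$ with $|\langle e,y\rangle|\ge0.9/\ell$. By comparison with a binomial variable, there are at least $\sigma^2n_0/4$ such vectors, except with probability exponentially small in $D$. Take a union bound over $e$ in a $1/(4\ell)$-net of the sphere. Outside an event of exponentially small probability, for every unit vector $e$ at least $\sigma^2n_0/4$ vectors $y\in V$ satisfy $|\langle e,y\rangle|\ge1/(2\ell)$. This gives (R2), with $c=c(d,\ell,p)$.

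To check (R3), let $s\ge2$ and $t=sD/2\ge D$. If $n\in[s,8s]$, then the first $n$ rounds contain at least $nD\log2\ge t$ letters. If they contain more than $t^2$ letters, then the product of the first $\lfloor t^2\rfloor$ ratios is at least $3^{-8s}$. A fixed letter with ratio $e^{-1/D}$ then occurs at most $8sD\log3\le18t$ times among the first $\lfloor t^2\rfloor$ letters, which has probability at most $t^{-\beta}$. By (N), the probability in (R3) is therefore at most $2t^{-\beta}\le s^{-\beta}$. Now Proposition \ref{prop:model} applies.
\end{proof}

The rest of this section is the proof of Proposition \ref{prop:model}. Below, $C$ denotes constants that depend only on $d$ and $q$, and $D$ is always assumed large in terms of $d,q,c,a,\beta$. Put
\[
N=d(q-1),\qquad m_0=8N+10,\qquad K=4m_0,
\]
\[
h=\lfloor\sqrt D\rfloor,\qquad M=2^h,\qquad R_j=M^j/6,\qquad c_1=c/400.
\]
The choice of $M$ ensures that every fixed power of $D$ is smaller than $M$, while every fixed power of $M$ is smaller than $e^{c_1D/4}$. We write $B(r)$ for the closed ball of radius $r$ about the origin.

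\subsection{The Fourier transform in one environment}

Define stopping times
\[
T_j=\min\{s\ge0:\|A_s\|\le M^{-j}\}.
\]
Then $M^{-j}/3\le\|A_{T_j}\|\le M^{-j}$. \emph{Stage} $j$ consists of the rounds $T_j<s\le T_{j+1}$, of which there are at most $h$. A stage is \emph{good} if all its rounds are good. Given the earlier stages, this fails with probability at most $he^{-cD}$. Let
\[
Q_j(\eta)=\sum_{T_j<s\le T_{j+1}}\ \sum_{y\in V_s}\|\langle\eta,A_{s-1}y\rangle\|_\Z^2,\qquad F_m=e^{-(Q_0+\cdots+Q_{m-1})}.
\]
Since $|\cos\pi x|\le\exp(-2\|x\|_\Z^2)$, we obtain from \eqref{eq:model} that
\begin{equation}\label{eq:FT}
|\widehat{\nu_\om}(\eta)|\le F_m(\eta)^2\qquad(\eta\in\R^d,\ m\ge1).
\end{equation}
Let $\Dk_j$ be the standard partition of $\R^d$ into cubes of diameter $R_j$. These partitions are nested. Set
\[
S_m=\sum_{\substack{I\in\Dk_0\\ I\cap B(R_m)\ne\varnothing}}\sup_IF_m,\qquad \gamma_m=\sup\{F_m(\eta):R_0\le|\eta|\le R_m\}.
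\]
Note that $\gamma_m\le1\le S_m$ and $\int_{B(R_m)}F_m\le S_m$.

\begin{lemma}\label{lem:sparse}
For all $m\ge1$ we have $\EE S_m^{2K}\le C^m$ and $\EE\gamma_m^2\le me^{-c_1D}$.
\end{lemma}

\begin{proof}
We claim that, if stage $j$ is good, then
\begin{equation}\label{eq:annulus}
Q_j(\eta)\ge c_1D\quad\text{whenever }R_j\le|\eta|\le R_{j+1}.
\end{equation}
As $s$ runs through the stage, the number $\|A_{s-1}\|\,|\eta|$ starts at a value at least $1/18$, ends at a value at most $1/2$, and drops by a factor of at most $3$ at each step. So for some $s$ it lies in $[1/18,1/2]$. For this round $|\langle\eta,A_{s-1}y\rangle|\le1/2$ for all $y\in V_s$, whence
\[
Q_j(\eta)\ge\sum_{y\in V_s}\langle A_{s-1}^\top\eta,y\rangle^2\ge cD/18^2.
\]
This proves \eqref{eq:annulus}. It follows that $\EE\gamma_m^2\le e^{-2c_1D}+mhe^{-cD}\le me^{-c_1D}$.

The function $Q_j^{1/2}$ is even and subadditive. Suppose that stage $j$ is good, and let $I'\in\Dk_{j+1}$. If $\eta,\eta'\in I'$ both satisfy $Q_j<c_1D/4$, then $Q_j(\eta-\eta')<c_1D$. By \eqref{eq:annulus}, $|\eta-\eta'|<R_j$. Thus $\{Q_j<c_1D/4\}\cap I'$ meets at most $C_d=(2\sqrt d+2)^d$ cubes of $\Dk_j$, and
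\[
\sum_{I\in\Dk_j,\ I\subset I'}\sup_Ie^{-Q_j}\le C_d+M^de^{-c_1D/4}\le2C_d.
\]
If the stage is not good, the same sum is at most $M^d$. Let $Y_j$ be $2C_d$ in the first case and $M^d$ in the second.

For $I\in\Dk_0$, bound $\sup_Ie^{-Q_j}$ by the supremum over the cube of $\Dk_j$ containing $I$, and then sum over one generation at a time. Since $B(R_m)$ meets at most $C_d$ cubes of $\Dk_m$, this gives $S_m\le C_dY_0\cdots Y_{m-1}$. Given the earlier stages, the expectation of $Y_j^{2K}$ is at most $(2C_d)^{2K}+M^{2Kd}he^{-cD}\le C$. The lemma follows.
\end{proof}

\subsection{Independent environments}

Let $\om^1,\ldots,\om^q$ be independent environments. Objects attached to $\om^l$ carry a superscript $l$. Let $\Fk_j$ be the $\sigma$-algebra generated by the first $T_j^l$ rounds of $\om^l$, for all $l$. In particular, $\Fk_0$ is trivial.

For fixed environments, take independent $X_l$ with laws $\nu_{\om^l}$, and let $\Theta$ be the law of $(X_1-X_q,\ldots,X_{q-1}-X_q)\in\R^N$. For $\xi=(\xi_1,\ldots,\xi_{q-1})\in\R^N$ we always put $\xi_q=-(\xi_1+\cdots+\xi_{q-1})$. With this convention, $\widehat\Theta(\xi)=\prod_{l=1}^q\widehat{\nu_{\om^l}}(\xi_l)$.

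Fix a Schwartz function $\Phi\ge0$ on $\R^N$ such that $\Phi(0)>0$ and $\widehat\Phi$ is supported in $B(1/(6\sqrt q))$. Choose $c_\Phi\in(0,1)$ with $\Phi\ge c_\Phi$ on $B(c_\Phi)$. Define
\[
\Phi_k(x)=M^{kN}\Phi(M^kx),\qquad J_k=\int\Phi_k\,d\Theta,\qquad J_k^*=\max(1,J_0,\ldots,J_k).
\]
Our goal is to bound $\EE J_k$. Since $\Phi\ge0$, these quantities control the mass of balls:
\begin{equation}\label{eq:balls}
\Theta(B(r))\le C(Mr)^NJ_{k-1}^*\quad\text{for all }r\ge M^{-(k-1)}.
\end{equation}
This is trivial if $r>c_\Phi$. Otherwise, take the largest $j$ with $r\le c_\Phi M^{-j}$. Then $j\le k-1$, $c_\Phi M^{-j}<Mr$, and $\Theta(B(r))\le c_\Phi^{-1}M^{-jN}J_j$.

We bound $J_k-J_{k-1}$ by looking back $m$ stages, where $m_0\le m\le k$. Put $i=k-m$. For each $l$, let
\[
b_l=M^iA^l_{T_i^l},
\]
a similarity with ratio in $[1/3,1]$. Let $F^l,S^l,\gamma^l$ denote the quantities $F_m,S_m,\gamma_m$ of the \emph{shifted} environment, formed by the rounds of $\om^l$ after time $T_i^l$. The $q$ shifted environments are independent of each other and of $\Fk_i$, and each has the law of $\om$. For $\zeta\in\R^N$, put
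\[
\varphi_l(\zeta)=F^l(b_l^\top\zeta_l)\,\one\{|b_l^\top\zeta_l|\le R_m\}\qquad(1\le l\le q).
\]
Any $q-1$ of the vectors $\zeta_1,\ldots,\zeta_q$ form a volume-preserving system of coordinates on $\R^N$. Hence, for each $l$,
\begin{equation}\label{eq:L1}
\int\prod_{l'\ne l}\varphi_{l'}(\zeta)\,d\zeta\le C\prod_{l'\ne l}S^{l'}.
\end{equation}
Finally, put
\[
Z=\prod_{l=1}^qS^l,\qquad W_l=\gamma^l\int\one\{|b_l^\top\zeta_l|\ge M^{m/3}\}\prod_{l'=1}^q\varphi_{l'}(\zeta)\,d\zeta .
\]
By \eqref{eq:L1}, $W_l\le CZ$.

\begin{lemma}\label{lem:step}
For $m_0\le m\le k$ we have $J_k\le J_{k-1}+\kappa_{k,m}J_{k-1}^*$, where
\[
\kappa_{k,m}=C\Bigl(M^{-m/4}Z+M^{2N}\sum_{l=1}^qW_l\Bigr).
\]
Moreover, $\kappa_{k,m}$ is $\Fk_{k+1}$-measurable.
\end{lemma}

\begin{proof}
Write $X_l=X_l'+X_l''$, where $X_l''$ is the sum of the terms $\eps_{s,y}A^l_{s-1}y$ with $s>T_i^l$. This gives $\Theta=\Theta'*\Theta''$. By (R1), $|X_l''|\le2DM^{-i}$, so $\Theta''$ is supported in $B(\delta)$, where $\delta=M^{1-i}$. In particular,
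\begin{equation}\label{eq:prefix}
\Theta'(B(r))\le\Theta(B(r+\delta))\qquad(r>0).
\end{equation}
Let $H=\Phi_k-\Phi_{k-1}$ and $g(x)=\int H(x+x'')\,d\Theta''(x'')$. Then
\[
J_k-J_{k-1}=\int g\,d\Theta'.
\]

We first estimate the contribution of $|x|>2\delta$. As $\Phi$ is a Schwartz function,
\[
|H(x)|\le CM^{(k-1)N}(M^{k-1}|x|)^{-N-1}.
\]
For such $x$ the same bound holds for $g$. By \eqref{eq:balls} and \eqref{eq:prefix}, the annulus $2^n\delta<|x|\le2^{n+1}\delta$ contributes at most
\[
CM^{(k-1)N}(M^{k-1}2^n\delta)^{-N-1}(M2^n\delta)^NJ_{k-1}^*=C2^{-n}M^{N-m}J_{k-1}^*.
\]
The sum over $n\ge1$ is at most $CM^{-m/4}J_{k-1}^*$.

The contribution of $|x|\le2\delta$ is at most
\[
\|g\|_\infty\,\Theta(B(3\delta))\le CM^{(2-i)N}J_{k-1}^*\int|\widehat H(\xi)|\,|\widehat{\Theta''}(\xi)|\,d\xi.
\]
Substitute $\xi=M^i\zeta$. On the support of $\widehat H$ we have $|\zeta_l|\le M^m/6=R_m$ for all $l\le q$. Applying \eqref{eq:FT} to the shifted environments, we see that the last expression is at most
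\[
CM^{2N}J_{k-1}^*\int|\widehat H(M^i\zeta)|\prod_{l=1}^q\varphi_l(\zeta)^2\,d\zeta.
\]

If $|\zeta|\le M^{m/2}$, then
\[
|\widehat H(M^i\zeta)|=|\widehat\Phi(M^{-m}\zeta)-\widehat\Phi(M^{1-m}\zeta)|\le CM^{1-m/2}.
\]
By \eqref{eq:L1}, this region contributes at most $CM^{1-m/2}Z$ to the integral, and $M^{2N+1-m/2}\le M^{-m/4}$ because $m\ge m_0$. If $|\zeta|>M^{m/2}$, then for some $l$ we have $|b_l^\top\zeta_l|\ge M^{m/2}/(3\sqrt q)\ge M^{m/3}$, and so $\varphi_l(\zeta)^2\le\gamma^l\varphi_l(\zeta)$. Since $|\widehat H|\le C$, this region contributes at most $C\sum_lW_l$. This proves the inequality.

The variable $\kappa_{k,m}$ depends only on the first $T_i^l$ rounds of each $\om^l$ and on the first $m$ stages of the shifted environments. In each environment, these rounds have total ratio at least $M^{-k}/9>M^{-k-1}$. So they all occur before time $T_{k+1}^l$.
\end{proof}

Set $\kappa_k=\min_{m_0\le m\le k}\kappa_{k,m}$. Lemma \ref{lem:step} yields
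\begin{equation}\label{eq:product}
J_k^*\le(1+\kappa_k)J_{k-1}^*\qquad(k\ge m_0).
\end{equation}
This holds for every realization of the environments. We are therefore free to choose $m$ according to how much fresh randomness is available, which is what the next lemma does.

\begin{lemma}\label{lem:moment}
There is $\eps(D)$, tending to $0$ as $D\to\infty$, such that for all $j\ge-1$ and $n\ge K$,
\[
\EE\bigl[\kappa_{j+n}+\kappa_{j+n}^K\,\big|\,\Fk_{j+1}\bigr]\le\eps(D)\,n^{-(1+\beta)/2}.
\]
\end{lemma}

\begin{proof}
Let $k=j+n$, and use the notation above with
\[
m=m_0+\Bigl\lceil\frac{3a\log n}{\log M}\Bigr\rceil,\qquad i=k-m.
\]
Since $n\ge4m_0$, we have $m\le m_0+1+\log n\le n/2-1$. Hence the number $i-(j+1)$ of stages between the conditioning and the shifted environments lies in $[n/2,n]$.

Fix $l$ and $\zeta_l\ne0$. Write $A^l_{T_i^l}=A^l_{T_{j+1}^l}A'$. Then $b_l^\top\zeta_l=(A')^\top\xi$, where $\xi\ne0$ is $\Fk_{j+1}$-measurable. The matrix $A'$ is the product of the linear parts of the first few rounds after time $T^l_{j+1}$, and these rounds are independent of $\Fk_{j+1}$. Its norm is within a factor $3$ of $M^{-(i-j-1)}$. By (R1), the number of rounds in the product lies in $[s,8s]$, where $s=nh/4$.

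Let $I\in\Dk_0$ contain a point $\eta$ with $|\eta|\ge M^{m/3}$. By the choice of $m$, we have $|\eta|\ge Mn^a\ge(sD)^a$. So $I$ lies within distance $(sD)^{-a}|\eta|$ of $\eta$, and (R3) gives
\[
\PP\bigl(b_l^\top\zeta_l\in I\,\big|\,\Fk_{j+1}\bigr)\le s^{-\beta}\le n^{-\beta}.
\]
Now condition on $\Fk_{j+1}$, on all the shifted environments, and on $b_{l'}$ for $l'\ne l$. By independence, this leaves the conditional law of $b_l$ unchanged. Summing over the cubes $I$, we find that for every fixed $\zeta$ the conditional expectation of
\[
\one\{|b_l^\top\zeta_l|\ge M^{m/3}\}\,\varphi_l(\zeta)
\]
is at most $n^{-\beta}S^l$. By \eqref{eq:L1}, the conditional expectation of $W_l$ is at most $Cn^{-\beta}\gamma^lZ$. Lemma \ref{lem:sparse} and the Cauchy--Schwarz inequality then give
\[
\EE\bigl[Z^{K-1}W_l\,\big|\,\Fk_{j+1}\bigr]\le Cn^{-\beta}\,\EE[\gamma^lZ^K]\le C^me^{-c_1D/2}n^{-\beta}.
\]
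Also, $\EE[Z^K\,|\,\Fk_{j+1}]\le C^m$. Since $Z\ge1$ and $W_l\le CZ$,
\[
\kappa_{k,m}+\kappa_{k,m}^K\le C\Bigl(M^{-m/4}Z^K+M^{2NK}Z^{K-1}\sum_lW_l\Bigr).
\]
Therefore
\[
\EE\bigl[\kappa_k+\kappa_k^K\,\big|\,\Fk_{j+1}\bigr]\le C^m\bigl(M^{-m/4}+M^{2NK}e^{-c_1D/2}n^{-\beta}\bigr).
\]
As $a\ge2\beta$, we have $M^{-m/4}\le M^{-1}n^{-\beta}$. As $C$ does not depend on $D$, we have
\[
C^m\le C^{m_0+1}n^{3a\log C/\log M}\le C^{m_0+1}n^{(\beta-1)/2}.
\]
The lemma follows, with $\eps(D)=C^{m_0+1}(M^{-1}+M^{2NK}e^{-c_1D/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Put $\psi_k=2^K(\kappa_k+\kappa_k^K)$. This is $\Fk_{k+1}$-measurable, and $(1+\kappa_k)^K\le1+\psi_k$. Since $\beta>1$, we can take $D$ so large that
\[
2^K\eps(D)\sum_{n\ge K}n^{-(1+\beta)/2}\le\frac12.
\]
Let $P$ be the set of integers $k>K$ in a fixed residue class modulo $K$. Distinct elements of $P$ differ by at least $K$. Apply Lemma \ref{lem:moment} repeatedly, starting from the last factor and using $j=-1$ for the first one. This gives
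\[
\EE\prod_{k\in P}(1+\psi_k)=\sum_{n=0}^\infty\ \sum_{\substack{k_1<\cdots<k_n\\ k_1,\ldots,k_n\in P}}\EE[\psi_{k_1}\cdots\psi_{k_n}]\le\sum_{n=0}^\infty2^{-n}=2.
\]
By H\"older's inequality over the $K$ residue classes, $\EE\prod_{k>K}(1+\kappa_k)\le2$. Trivially $J_K^*\le CM^{KN}$, so \eqref{eq:product} implies
\begin{equation}\label{eq:bounded}
\sup_k\EE J_k\le CM^{KN}<\infty.
\end{equation}

Let $\nu=\EE\nu_\om$. After averaging over the independent environments, $X_1,\ldots,X_q$ are independent with law $\nu$. Partition $\R^d$ into cubes of side $\delta_k=c_\Phi M^{-k}/\sqrt{dq}$, and let $g_k$ be the function equal to $\delta_k^{-d}\nu(I)$ on each such cube $I$. If all the $X_l$ lie in the same cube, then $\Phi_k(X_1-X_q,\ldots,X_{q-1}-X_q)\ge c_\Phi M^{kN}$. Hence
\[
\|g_k\|_q^q=\delta_k^{-N}\sum_I\nu(I)^q\le C\,\EE J_k.
\]
By \eqref{eq:bounded}, the $g_k$ are bounded in $L^q$. The measures $g_k\,dx$ converge weakly to $\nu$, so $\nu$ has a density in $L^q$.
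\end{proof}

\section{Absolute continuity: Proofs of Theorems \ref{mainthm:plane}, \ref{mainthm:line} and \ref{mainthm:space}}

\subsection{Varj\'u's bound for random walks on compact groups}

For Theorem \ref{mainthm:space} we need a weak substitute for the spectral gap. Let $G$ be a compact connected semisimple Lie group, and let $\mu$ be a probability measure on $G$. Put
\[
\gap_r(\mu)=1-\max_\pi\|\pi(\mu)\|,
\]
where $\pi$ ranges over the non-trivial irreducible unitary representations whose highest weight has norm at most $r$.

\begin{thm}[{\cite[Theorem 6]{Varju13}}]\label{thm:varju}
There are $c,A,r_0>0$, depending only on $G$, such that for every probability measure $\mu$ on $G$ and every $r\ge r_0$,
\[
\gap_r(\mu)\ge c\,\gap_{r_0}(\mu)\,(\log r)^{-A}.
\]
\end{thm}

This gives equidistribution at polynomially small scales, which is all that (N) asks for.

\begin{prop}\label{prop:sphere}
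Let $d\ge3$ and $p\in\PP_\Lambda$, and suppose that $(U_i^0)$ generate a dense subgroup of $\SO(d)$. There are a neighborhood $\mathcal U$ of $(U_i^0)$ and a number $t_0$ such that, for every IFS \eqref{eq:IFS} with $(U_i)\in\mathcal U$, the inequality in {\rm(N)} holds with $a=3$ and $\beta=2$ for all $t\ge t_0$. Moreover, for all large $\ell$ the set $\{U^0_w:w\in\Lambda^\ell\}$ is $1/10$-dense in $\SO(d)$ for the operator norm.
\end{prop}

\begin{proof}
Let $\mu_0=\sum_ip_i\delta_{U_i^0}$, and let $\pi$ be a non-trivial irreducible representation. If $\pi(\mu_0)$ had an eigenvalue of modulus $1$, then by strict convexity the corresponding eigenvector would be a common eigenvector of the $\pi(U_i^0)$. It would span an $\SO(d)$-invariant line, which is impossible because $\SO(d)$ has no non-trivial characters. Thus $\pi(\mu_0)^n\to0$. It follows that $\mu_0^{*n}$ converges weakly to Haar measure, which proves the last assertion.

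It also follows that $\gap_{r_0}(\mu_0^{*n_1})>0$ for some $n_1$. By continuity, $\gap_{r_0}(\mu^{*n_1})$ is bounded away from zero when $\mu=\sum_ip_i\delta_{U_i}$ and $(U_i)$ lies in a small neighborhood $\mathcal U$. In the rest of the proof, constants are uniform on $\mathcal U$.

Let $x=\xi/|\xi|$, $e=\zeta/|\zeta|$ and $r=\lceil t^5\rceil$, and consider the polynomial
\[
\phi(y)=\Bigl(\frac{1+\langle y,e\rangle}2\Bigr)^r=\Bigl(1-\frac{|y-e|^2}4\Bigr)^r
\]
on the unit sphere. It takes values in $[0,1]$, and its mean $\bar\phi$ is $O(r^{-(d-1)/2})=O(t^{-5})$. The function $\phi-\bar\phi$ is a sum of spherical harmonics of degrees $1,\ldots,r$. On the space spanned by these harmonics, the highest weights are $O(r)$, and the supremum norm is $O(r^d)$ times the $L^2$ norm. Apply Theorem \ref{thm:varju} to $\mu^{*n_1}$. For a random word $w$ of length $n\ge t$, we obtain
\[
\EE\,\phi(U_w^\top x)\le\bar\phi+O\bigl(r^d\exp(-c'n(\log r)^{-A})\bigr)=O(t^{-5}).
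\]
If $|\Gamma_n^\top\xi-\zeta|\le t^{-3}|\zeta|$, then $|U_w^\top x-e|\le2t^{-3}$, and so $\phi(U_w^\top x)\ge1-rt^{-6}\ge1/2$. For each $n$ this event therefore has probability $O(t^{-5})$. Summing over $n\in[t,t^2]$ gives $O(t^{-3})$, which is at most $t^{-2}$ for large $t$.
\end{proof}

\subsection{Proofs of main results}

In each case we verify (S) and (N), with constants that do not depend on the ratios or the translations. Note that appending a common suffix to $u$ and $u'$ does not change the constant $f_{u'}-f_u$. So these words may be lengthened at will. We also use the standard fact that a multinomial distribution with $n$ trials and $k$ outcomes, of fixed positive probabilities, has all its atoms of size $O(n^{-(k-1)/2})$.

\begin{proof}[Proof of Theorem \ref{mainthm:plane}]
Write $f_i(z)=\lam_iz+(1-\lam_i)z_i$, where $z_i$ is the fixed point. Then
\begin{equation}\label{eq:commutator}
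f_i\circ f_j-f_j\circ f_i=(1-\lam_i)(1-\lam_j)(z_i-z_j).
\end{equation}
If there is no common fixed point, this is a non-zero constant $v$ for some $i,j$.

Next, choose letters $i',j'$ with $\theta_{i'}\ne\theta_{j'}$, and let $\vartheta=2\pi(\theta_{i'}-\theta_{j'})$. By \eqref{eq:dioph}, $\sin\vartheta\ne0$. The rotations of the words $(j')^{\ell}$ and $(j')^{\ell-1}i'$ differ by the angle $\vartheta$. For every unit vector $e$, one of these two words $w$ therefore satisfies $|\langle e,U_wv\rangle|\ge|v|\,|\sin\vartheta|/2$. So (S) holds for any $\ell\ge2/|\sin\vartheta|$.

Let $\theta\in\R^k$ be the vector of distinct angles, let $c,b$ be as in \eqref{eq:dioph}, and put $a=2b+2$. Let $\mathbf n(n)\in\Z^k$ count how many of the first $n$ letters have each of these angles. The rotation angle of $\Gamma_n$ is $2\pi\langle\mathbf n(n),\theta\rangle$. Fix $t,\xi,\zeta$. The inequality $|\Gamma_n^\top\xi-\zeta|\le t^{-a}|\zeta|$ forces $\langle\mathbf n(n),\theta\rangle$ to lie, modulo $1$, in a fixed interval of length at most $t^{-a}$.

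If two different count vectors with entries in $[0,t^2]$ had this property, then \eqref{eq:dioph} would give $ct^{-2b}\le t^{-a}$, which is false for large $t$. So there is at most one such vector. It also determines $n$, as the sum of its entries. Hence the probability in (N) is at most one atom of a multinomial distribution with at least $t$ trials. This is $O(t^{-(k-1)/2})=O(t^{-3/2})$. Thus (N) holds with $\beta=5/4$ when $D$ is large, and Theorem \ref{mainthm:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:line}]
By \eqref{eq:commutator}, (S) holds with $\ell=2$. Let $\alpha\in\R^k$ be the vector of distinct exponents, with constants $c,b$ in \eqref{eq:dioph}, and put $a=2b+2$. With count vectors defined as before, $\Gamma_n=\lam^{\langle\mathbf n(n),\alpha\rangle}$. Also $1/\log(1/\lam)=D\max_i\alpha_i$.

Let $t\ge D$. Suppose that two count vectors $\mathbf n\ne\mathbf n'$ with entries in $[0,t^2]$ both satisfy the inequality in (N). Then
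\[
ct^{-2b}\le|\langle\mathbf n-\mathbf n',\alpha\rangle|\le\frac{3t^{-a}}{\log(1/\lam)}\le3t^{1-a}\max_i\alpha_i,
\]
which is false for large $t$. As in the previous proof, (N) holds with $\beta=5/4$, and Theorem \ref{mainthm:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:space}]
Hypothesis (N) is given by Proposition \ref{prop:sphere}, once $D\ge t_0$. By the same proposition, we can fix $\ell\ge\max(\ell_0,2)$ such that $\{U_w^0:w\in\Lambda^\ell\}$ is $1/10$-dense. After shrinking $\mathcal U$, the set $\{U_w:w\in\Lambda^\ell\}$ is $1/2$-dense for every $(U_i)\in\mathcal U$. Some rotation takes $v/|v|$ to any given unit vector $e$, so some $w\in\Lambda^\ell$ satisfies $\langle e,U_wv\rangle\ge|v|/2$. This is (S), and Theorem \ref{mainthm:criterion} applies.
\end{proof}

\section{Further results}\label{sec:further}

\subsection{Randomly rotated Bernoulli convolutions}\label{subsec:rotated}

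Fix $v\in\R^d\setminus\{0\}$ and a finitely supported probability measure $\mu$ on $\SO(d)$. Let $O_1,O_2,\ldots$ be independent with law $\mu$, and let $\nu_{\lam,\mu}$ be the law of
\[
\sum_{n=0}^\infty\pm\lam^nO_1\cdots O_nv,
\]
where the signs are fair and independent of everything else. When $d=2$ and $\mu$ is a point mass, this is a complex Bernoulli convolution. The question of absolute continuity near $1$ has a positive answer once the rotations are sufficiently random.

\begin{cor}
Suppose that either $d\ge3$ and the support of $\mu$ generates a dense subgroup of $\SO(d)$, or $d=2$ and the support of $\mu$ consists of the rotations by angles $2\pi\theta_1,\ldots,2\pi\theta_k$, where $k\ge4$ and $\theta$ is Diophantine. For every $q\in(1,\infty)$ there is $\rho<1$ such that $\nu_{\lam,\mu}$ has a density in $L^q$ for all $\lam\in(\rho,1)$.
\end{cor}

\begin{proof}
This is the self-similar measure of the maps $x\mapsto\lam Ux\pm v$, with $U$ in the support of $\mu$. Two of these maps differ by the constant $2v$, so Theorem \ref{mainthm:space} or Theorem \ref{mainthm:plane} applies.
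\end{proof}

\subsection{Larger systems}

If there are a few more Diophantine angles, the remaining ones can be arbitrary.

\begin{cor}
The conclusion of Theorem \ref{mainthm:plane} holds whenever some eight of the numbers $\theta_i$ form a Diophantine vector. The threshold $\rho$ depends only on this vector, on $p$ and on $q$.
\end{cor}

\begin{proof}
Condition (S) is checked as before, with $i',j'$ among the eight distinguished letters. For (N), fix $n\in[t,t^2]$. Except with probability exponentially small in $t$, a fixed positive proportion of the first $n$ letters are distinguished. Condition on their positions and on all the other letters. As before, at most one count vector for the distinguished letters is compatible with the inequality in (N), and it has probability $O(t^{-7/2})$. Summing over $n$ gives $O(t^{-3/2})$.
\end{proof}

\subsection{Commuting rotations in higher dimensions}

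The authors of \cite{SS16} point out that their method breaks down in dimension three and higher because the linear parts act reducibly. Irreducibility is not needed in Theorem \ref{mainthm:criterion}. Consider an IFS on $\C^{d'}$ of the form
\[
f_i(z)=\bigl(r_ie^{2\pi\sqrt{-1}\,\theta_{ij}}z_j+a_{ij}\bigr)_{j=1}^{d'}\qquad(1\le i\le k).
\]

\begin{cor}
Suppose that $k\ge4$ and that $(\theta_{ij})\in\R^{kd'}$ is Diophantine. For every $p$ and every $q\in(1,\infty)$ there is $\rho<1$ such that, for all $r\in(\rho,1)^k$ and all translations, $\nu$ has a density in $L^q$ unless it is supported on a proper affine subspace.
\end{cor}

\begin{proof}
If $\nu$ is not supported on a proper affine subspace, then for each $j$ the $j$-th coordinates of the fixed points are not all equal. Let $u=(12)^n(13)^n\cdots(1k)^n$, and obtain $u'$ by swapping the two letters in a uniformly random subset of these pairs. By \eqref{eq:commutator}, $v=f_{u'}-f_u$ is constant, and each of its coordinates is a random subset sum of a list with at least $n$ non-zero entries. By the Erd\H{o}s--Littlewood--Offord inequality \cite{Erdos45}, each coordinate vanishes with probability $O(n^{-1/2})$. So for $n$ large in terms of $d'$, some choice of $u'$ makes all coordinates of $v$ non-zero.

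After a diagonal change of variables, which preserves the linear parts, $v=(1,\ldots,1)$. The powers of $U_1U_2^{-1}$ are dense in the torus of diagonal rotations. Hence, for $\ell$ large in terms of the angles, every unit vector $e$ satisfies $\langle e,U_wv\rangle\ge1/2$ for some word $w=1^m2^{\ell-m}$. This gives (S).

For (N), choose $j$ with $|\zeta_j|\ge|\zeta|/\sqrt{d'}$. The inequality in (N) determines the rotation angle of $\Gamma_n$ in the $j$-th coordinate up to an error $O(t^{-a})$. We conclude as in the proof of Theorem \ref{mainthm:plane}, using the Diophantine vector $(\theta_{ij})_{i=1}^k$.
\end{proof}

\subsection{The homogeneous case?}\label{subsec:open}

The proof uses the randomness of the linear parts in an essential way. For a homogeneous system the walk $\Gamma_n$ is deterministic, and (N) fails. With two or three angles, the counting argument above gives only $\beta\le1$, and the series in the proof of Proposition \ref{prop:model} diverges. So the question of absolute continuity for all $\lam$ near $1$ remains open for real and complex Bernoulli convolutions.

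In dimension $d\ge3$, the construction of the environment needs two words whose maps differ by a translation. When the rotations generate a free semigroup there are no such words, and we do not know how to remove the spectral gap from Theorem \ref{thm:LV}. Finally, our threshold $\rho$ depends on $q$, and we do not know whether the densities in Theorems \ref{mainthm:plane}, \ref{mainthm:line} and \ref{mainthm:space} are bounded or continuous for all ratios near $1$.

\end{document}
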